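\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newenvironment{proof}[1][Proof]{\medskip\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\nxt}{\operatorname{next}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\Ew}{\operatorname{Ew}_\theta}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sk}[1]{\left\langle{#1}\right\rangle}

\begin{document}

\begin{center}
{\LARGE Long-range order and Poisson--Dirichlet cycles in the quantum Heisenberg ferromagnet with long-range interactions}\\[4mm]
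{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
We consider the isotropic quantum Heisenberg ferromagnet of arbitrary spin on $\Z^d$, with couplings bounded below by a multiple of $|x-y|^{-\alpha}$. For every $\alpha<2d$, we prove long-range order and spontaneous magnetization at low temperature. In dimensions one and two this range of $\alpha$ is optimal. For the associated interchange model with any cycle weight $\theta>0$, we prove that macroscopic cycles exist and that their lengths follow the Poisson--Dirichlet law with parameter $\theta$. The proofs reduce a uniformly coupled block to an effective model which does not see the remaining couplings.
\end{abstract}

\section{Introduction}

\subsection{History of the Heisenberg ferromagnet and related models}

Dyson \cite{Dys69} proved that the Ising chain with couplings $|x-y|^{-\alpha}$, $1<\alpha<2$, is ordered at low temperature. He compared the chain with a hierarchical model by means of Griffiths' inequalities. In the same paper he discussed the extension to Heisenberg ferromagnets, where this comparison is not available. For classical spins with a continuous symmetry, long-range couplings were treated by Kunz and Pfister \cite{KP76} and by Fr\"ohlich, Israel, Lieb, and Simon \cite{FILS78}. The second of these works uses reflection positivity. That method applies to quantum antiferromagnets \cite{DLS78}, but Speer \cite{Spe85} showed that the quantum ferromagnet is not reflection positive. In the opposite direction, the Mermin--Wagner theorem \cite{MW66}, in the form given by Bruno \cite{Bru01}, excludes spontaneous magnetization for $d\in\{1,2\}$ and $\alpha\ge 2d$. To our knowledge, order has not been proved for the quantum ferromagnet in these dimensions for any $\alpha\in(d,2d)$.

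T\'oth \cite{Tot93} expressed the ferromagnet of spin $1/2$ by a product of random transpositions in which every cycle receives the weight $\theta=2$. Long-range order corresponds to cycles of macroscopic length. On the complete graph, such cycles were found by Schramm \cite{Sch05} for $\theta=1$, see also Berestycki \cite{Ber11}, and by Bj\"ornberg \cite{Bjo15} for $\theta>1$. Adamczak, Kotowski, and Mi{\l}o\'s \cite{AKM21} treat the Hamming graph, and Poudevigne \cite{Pou22} treats random regular graphs. For $\theta=1$, Elboim and Sly \cite{ES22} prove that the nearest-neighbor model on $\Z^d$, $d\ge5$, has infinite cycles.

Goldschmidt, Ueltschi, and Windridge \cite{GUW11} conjectured that the macroscopic cycles follow the Poisson--Dirichlet law $\PD(\theta)$. For $\theta=1$ on the complete graph this is Schramm's theorem. For $\theta=2,3,\ldots$ on the complete graph, Bj\"ornberg, Fr\"ohlich, and Ueltschi \cite{BFU20} confirm it for a family of observables coming from the spin system. We are not aware of a proof of the full law for $\theta\ne1$.

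The starting point of the present work is a paper on a different model. Disertori, Merkl, and Rolles \cite{DMR21} show that in the hierarchical $H^{2|2}$-model a block which is coupled uniformly to its surroundings acts as a single spin, whatever the couplings inside it are. Blocks of $n$ sites with pair coupling $w$ then interact with effective strength $n^2w$. Order follows by adding up one error term per scale, each of them roughly an inverse power of the effective coupling. The reduction is applied to Euclidean long-range weights in \cite{DMR23} and to recurrence in \cite{WZ25}.

We carry this scheme over to the quantum ferromagnet. The role of supersymmetry is taken by two statements about uniform couplings which hold whatever permutation the other couplings produce (Lemmas \ref{le:block} and \ref{le:effective}). For this reason no correlation inequality is needed to pass from hierarchical to Euclidean couplings.

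Several further ingredients come from earlier work. That a uniform transposition rarely splits off a short cycle is Schramm's observation \cite{Sch05}. That the weight $\theta$ changes intensities only by a bounded factor is used in \cite{AKM21}. Lowering an external parameter while the couplings are switched on scale by scale is modeled on the treatment of ultrametric random matrices by von Soosten and Warzel \cite{vSW19}. Characters are used to study products of random permutations in \cite{Gam06,Sta11}, and the matrix inverted in the proof of Lemma \ref{le:effective} is the one from Weingarten calculus \cite{Col03}.

\subsection{The models on general graphs}

\paragraph{Overview of the paper.}
The main results are Theorem \ref{thm:main} on the ferromagnet and Theorem \ref{thm:cycles} on its cycles. They follow from Theorems \ref{thm:blocks} and \ref{thm:PD}, which hold on arbitrary finite vertex sets and are proved in Section \ref{sec:derivation}. Section \ref{sec:order} applies them to $\Z^d$. Two standard formulas are derived in the appendix.

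\paragraph{The ferromagnet.}
Let $Q$ be a finite set and $S\in\{\frac12,1,\frac32,\ldots\}$. Let $\bS_x=(S_x^1,S_x^2,S_x^3)$, $x\in Q$, be the spin operators on $\bigotimes_{x\in Q}\C^{2S+1}$, and put $S_Q^3:=\sum_{x\in Q}S_x^3$. Given couplings $J_{xy}=J_{yx}\ge0$, an inverse temperature $\beta>0$, and a field $b\ge0$, we set
\begin{align}
H:=-\sum_{\{x,y\}\subseteq Q,\ x\neq y}J_{xy}\,\bS_x\cdot\bS_y,\qquad
\sk{O}_{\beta,b}:=\frac{\Tr Oe^{-\beta(H-bS_Q^3)}}{\Tr e^{-\beta(H-bS_Q^3)}}.
\end{align}

\paragraph{The interchange model.}
Let $\Lambda$ be a set of $V$ sites with weights $W_{xy}=W_{yx}\ge0$. A \emph{link} is a triple $e=(x,y,t)\in\Lambda^2\times(0,1)$. Its endpoints are the \emph{tail} $(x,t)$ and the \emph{head} $(y,t)$. Under a reference measure $P$, let $\omega$ be a Poisson process of links with intensity $W_{xy}\,dt$. Let $\pi_*$ be an independent random permutation of $\Lambda$ with an arbitrary law. We call it the \emph{twist}; it is needed only for spins $S>1/2$.

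Permutations are composed from right to left. Let $\pi_t$ be obtained by applying the transpositions $(x\,y)$ of the links up to time $t$ in chronological order, and let $\pi=\pi(\omega):=\pi_*\pi_1$. The path $t\mapsto(\pi_t(z),t)$ is the \emph{strand} of $z\in\Lambda$. Links with $x=y$ have no effect, so we may take $W_{xx}$ as large as we wish.

We write $\cyc(\pi)$ for the number of cycles of $\pi$ and $\ell_x=\ell_x(\pi)$ for the length of the cycle containing $x$. The interchange model with cycle weight $\theta>0$ is the probability measure
\begin{align}
dP_\theta:=\frac{\theta^{\cyc(\pi)}}{E[\theta^{\cyc(\pi)}]}\,dP.
\end{align}
Throughout, $\kappa:=\max\{\theta,\theta^{-1}\}$. Adding a link $e=(x,y,t)$ has the effect
\begin{align}
\label{eq:add-link}
\pi(\omega\cup e)=\pi(\omega)\,(x'\,y')\quad\text{with}\quad x'=\pi_t^{-1}(x),\ y'=\pi_t^{-1}(y).
\end{align}
This changes the number of cycles by at most one. Hence the Mecke formula \cite[Theorem 4.1]{LP17} takes the following form. If $\mu$ is the intensity measure and $F$ is bounded and measurable, then
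\begin{align}
\label{eq:mecke}
E_\theta\Big[\sum_{e\in\omega}F(e,\omega\setminus e)\Big]
=\int\mu(de)\,E_\theta[\lambda(e,\omega)F(e,\omega)],
\end{align}
where $\lambda(e,\omega):=\theta^{\cyc(\pi(\omega\cup e))-\cyc(\pi(\omega))}\in[\kappa^{-1},\kappa]$. The dependence on the twist is suppressed. The formula remains valid if the links carry additional labels.

\paragraph{Cycle lengths.}
Let $p(\pi)$ be the sequence of cycle lengths divided by $V$, arranged in decreasing order and continued by zeros. It belongs to
\begin{align}
\Delta:=\Big\{p=(p_i)_{i\ge1}:p_1\ge p_2\ge\cdots\ge0,\ \sum_ip_i\le1\Big\},
\end{align}
which is compact in the product topology. For a partition $\Pi=\{I_1,\ldots,I_j\}$ of $\{1,\ldots,m\}$, put
\begin{align}
f_\Pi(p):=\sum_{i_1,\ldots,i_j\text{ distinct}}p_{i_1}^{|I_1|}\cdots p_{i_j}^{|I_j|},\qquad
\Ew(\Pi):=\frac{\theta^j\prod_{i=1}^j(|I_i|-1)!}{\theta(\theta+1)\cdots(\theta+m-1)}.
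\end{align}
Thus $f_\Pi(p(\pi))$ is the probability that the cycles of $\pi$ induce the partition $\Pi$ on $m$ independent uniform sites. A random element $X$ of $\Delta$ with law $\PD(\theta)$ satisfies $\sum_iX_i=1$ and Ewens' sampling formula $E[f_\Pi(X)]=\Ew(\Pi)$; see \cite[Chapters 2 and 3]{Pit06}.

\section{Long-range model and results}

\subsection{Definition and long-range order}

Let $d\ge1$ and $Q=Q_L:=\{0,\ldots,L-1\}^d$, and let $|\cdot|$ be the maximum norm. Our only assumption on the couplings is that for some $c_0>0$ and all $L$,
\begin{align}
\label{eq:assumption}
J_{xy}\ge c_0\,\frac{\log^4(1+|x-y|)}{|x-y|^{2d}}\qquad\text{for all }x\ne y\text{ in }Q_L.
\end{align}
It holds for $J_{xy}=|x-y|^{-\alpha}$ with any $\alpha<2d$. The couplings need not be translation invariant and may depend on $L$. In particular, power laws with periodic boundary conditions are included.

\begin{theorem}[Long-range order and spontaneous magnetization]
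\label{thm:main}
Assume \eqref{eq:assumption}. There is $C=C(d,S,c_0)$ such that for all $\beta>0$ and $b>0$,
\begin{align}
\label{eq:lro}
\liminf_{L\to\infty}\frac1{|Q|^2}\sum_{x,y\in Q}\sk{\bS_x\cdot\bS_y}_{\beta,0}&\ge S^2(1-C\beta^{-1/3}),\\
\label{eq:magnetization}
\liminf_{L\to\infty}\frac1{|Q|}\sk{S_Q^3}_{\beta,b}&\ge S(1-C\beta^{-1/3}).
\end{align}
\end{theorem}

Together with \cite{Bru01}, this decides the question for summable power laws in dimensions one and two: the ferromagnet with $J_{xy}=|x-y|^{-\alpha}$, $\alpha>d$, is spontaneously magnetized at low temperature if and only if $\alpha<2d$.

\begin{theorem}[Macroscopic cycles and their law]
\label{thm:cycles}
Assume \eqref{eq:assumption}, and let $\theta,\beta>0$. Consider the interchange model on $Q_L$ with $W=\beta J/4$ and trivial twist. Every weak limit point of the law of $p(\pi)$ as $L\to\infty$ is the law of $MX$, where $X$ has law $\PD(\theta)$ and $M\in[0,1]$ is independent of $X$. Moreover, $E[M]\ge1-C\beta^{-1/3}$ with $C=C(d,\theta,c_0)$.
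\end{theorem}

\subsection{Effective couplings}

We return to an arbitrary set $\Lambda$ with an arbitrary twist.

\paragraph{Blocks.}
Let $\cP_0,\ldots,\cP_N$ be partitions of $\Lambda$ with $\cP_N=\{\Lambda\}$. Their elements are called blocks. Let $n_l:=V/|\cP_l|$ be the mean size of a block at level $l$, and put $n_{-1}:=1$. We assume that there are $w_0,\ldots,w_N>0$ such that
\begin{align}
\label{eq:domination}
W_{xy}\ge\sum_{l=0}^Nw_l\,1_{\{x,y\text{ lie in the same block of }\cP_l\}}\qquad\text{for all }x\neq y.
\end{align}

\paragraph{Rescaled weights.}
Following \cite{DMR21}, we attach to level $l$ an effective coupling $g_l$, and we collect the errors of all levels in a number $R$:
\begin{align}
\label{eq:def-R}
g_l:=n_l^2w_l,\qquad R:=\sum_{l=0}^N\Big(\frac{n_l}{n_{l-1}}\Big)^{1/2}g_l^{-1/3}.
\end{align}

\begin{theorem}[Bound by the effective couplings]
\label{thm:blocks}
Assume \eqref{eq:domination}. For all $\theta>0$ and $\delta>0$,
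\begin{align}
\frac1V\sum_{x\in\Lambda}P_\theta(\ell_x\le\delta V)\le22\kappa\,(\sqrt\delta+R).
\end{align}
\end{theorem}

The law of the macroscopic cycles is determined by the top level alone.

\begin{theorem}[Poisson--Dirichlet law]
\label{thm:PD}
Fix $\theta>0$. Consider a sequence of interchange models with
\begin{align}
\label{eq:assumption-PD}
V\to\infty\qquad\text{and}\qquad V^2\min_{x\ne y}W_{xy}\to\infty.
\end{align}
Then every weak limit point of the law of $p(\pi)$ under $P_\theta$ is the law of $MX$, where $X$ has law $\PD(\theta)$ and $M\in[0,1]$ is independent of $X$.
\end{theorem}

Theorem \ref{thm:PD} also covers the complete graph with $W_{xy}=\beta/V$, for all $\beta,\theta>0$.

\section{Derivation of the effective models}
\label{sec:derivation}

\subsection{Reduction to block spins}

For $h>0$ and a permutation $\pi$ of $\Lambda$, we define
\begin{align}
\Psi_h(\pi):=\frac1V\sum_{x\in\Lambda}e^{-h\ell_x},\qquad
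\varphi_x:=h\ell_xe^{-h\ell_x},\qquad
\Phi_h(\pi):=\frac1V\sum_{x\in\Lambda}\varphi_x=-h\,\partial_h\Psi_h(\pi).
\end{align}
The parameter $h$ plays the role of a magnetic field. The quantity $\Psi_h$ measures the fraction of sites in cycles shorter than $1/h$. Lowering the field increases $\Psi_h$ at a rate given by $\Phi_h$. The next lemma shows that uniform links inside blocks compensate for this. In its proof, a block $B$ enters only through the block spin $\sum_{x\in B}\varphi_x$.

\begin{lemma}[Effect of a uniform coupling]
\label{le:block}
Let $\pi$ be any permutation of $\Lambda$, let $\cP$ be a partition of $\Lambda$ into $V/n$ blocks, and let $\lambda_{xy}\in[\kappa^{-1},\kappa]$. Then, for all $h>0$,
\begin{align}
\label{eq:block}
\sum_{B\in\cP}\sum_{x,y\in B}\lambda_{xy}\big[\Psi_h(\pi\,(x\,y))-\Psi_h(\pi)\big]
\le-\frac{2n}{\kappa h}\,\Phi_h(\pi)^2+\frac{3\kappa}{h^2}.
\end{align}
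\end{lemma}

\begin{proof}
A cycle of length $i$ contributes $ie^{-hi}$ to $V\Psi_h$. Merging cycles of lengths $i$ and $j$ lowers $V\Psi_h$ by
\begin{align}
D(i,j):=ie^{-hi}(1-e^{-hj})+je^{-hj}(1-e^{-hi}),
\end{align}
and the opposite splitting raises it by the same amount.

\emph{Merging.} If $x$ and $y$ lie in different cycles, these are merged. Since $1-e^{-r}\ge re^{-r}$, we have $D(\ell_x,\ell_y)\ge2\varphi_x\varphi_y/h$. The Cauchy--Schwarz inequality gives
\begin{align}
\label{eq:block-spins}
\sum_{B\in\cP}\sum_{x,y\in B}\frac{2\varphi_x\varphi_y}h
=\frac2h\sum_{B\in\cP}\Big(\sum_{x\in B}\varphi_x\Big)^2\ge\frac{2nV}h\,\Phi_h(\pi)^2.
\end{align}
The pairs in a common cycle, including those with $x=y$, contribute to the left-hand side at most
\begin{align}
\sum_{x\in\Lambda}\frac{2\ell_x\varphi_x^2}h\le\frac{2V}{h^2}\,\sup_{r>0}r^3e^{-2r}\le\frac V{h^2}.
\end{align}
Hence the merging pairs contribute at most $-2n\Phi_h^2/(\kappa h)+1/(\kappa h^2)$ to the left-hand side of \eqref{eq:block}.

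\emph{Splitting.} Fix $x$. For $y=\pi^j(x)$ with $1\le j<\ell_x$, the cycle of $x$ splits into cycles of lengths $j$ and $\ell_x-j$. We have
\begin{align}
\sum_{j=1}^{\ell_x-1}D(j,\ell_x-j)\le2\sum_{j=1}^\infty je^{-hj}=\frac1{2\sinh^2(h/2)}\le\frac2{h^2}.
\end{align}
Hence the splitting pairs contribute at most $2\kappa/h^2$. Adding the two bounds proves the lemma.
\end{proof}

We now lower the field and switch on the levels one after the other. All other links are present from the start.

\begin{proof}[Proof of Theorem \ref{thm:blocks}]
Put $h:=1/(\delta V)$. Since $1_{\{\ell_x\le\delta V\}}\le e^{1-h\ell_x}$ and $8e<22$, it suffices to show
\begin{align}
\label{eq:claim-Psi}
E_\theta[\Psi_h(\pi)]\le8\kappa\big((hV)^{-1/2}+R\big).
\end{align}
Let $h_l:=g_l^{2/3}/n_l$, so that $R=\sum_{l=0}^N(n_{l-1}h_l)^{-1/2}$. For every permutation we have
\begin{align}
\label{eq:initial}
\Psi_{h_0}\le e^{-h_0}\le h_0^{-1/2}.
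\end{align}
This proves \eqref{eq:claim-Psi} if $h\ge h_0$. From now on let $h<h_0$. For $u\in(h,h_0)$ set
\begin{align}
l(u):=\max\{l\le N:h_l\ge u\},\qquad n(u):=n_{l(u)}.
\end{align}

\emph{Labels.} Consider a Poisson process of links $(x,y,t)$ with labels $u\in(h,h_0)$ and intensity
\begin{align}
\label{eq:label-intensity}
\Big(\frac u{n(u)}\Big)^{1/2}1_{\{x,y\text{ lie in the same block of }\cP_{l(u)}\}}\,dt\,du.
\end{align}
The labels with $l(u)=l$ use a weight of at most $\int_0^{h_l}(u/n_l)^{1/2}du=\frac23w_l$. By \eqref{eq:domination}, we can therefore realize $\omega$ under $P$ as the union of this process and an independent Poisson process of unlabeled links. The measure $P_\theta$ is defined on the enlarged space by the same density as before.

Let $\omega^u$ consist of the unlabeled links and the links with label larger than $u$, and let $\pi^u:=\pi(\omega^u)$. Then $\pi^h=\pi$. Following $\Psi_u(\pi^u)$ from $u=h_0$ down to $u=h$, we obtain almost surely
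\begin{align}
\label{eq:path}
\Psi_h(\pi)=\Psi_{h_0}(\pi^{h_0})+\int_h^{h_0}\Phi_u(\pi^u)\,\frac{du}u
+\sum_{(e,u)}\big[\Psi_u(\pi(\omega^u\cup e))-\Psi_u(\pi^u)\big],
\end{align}
where the sum runs over the labeled links.

\emph{Estimate of the jumps.} We compute the expectation of this sum by \eqref{eq:mecke}. Note that $\omega^u$ is not affected by a link with label exactly $u$. Fix $\omega$, $u$, and $t$. By \eqref{eq:add-link}, applied to $\omega^u$, the sum over $x$ and $y$ has the form of the left-hand side of \eqref{eq:block}. The permutation is $\pi^u$, and the partition is the image of $\cP_{l(u)}$ under a bijection of $\Lambda$. The factors $\lambda(e,\omega)$ depend on all of $\omega$, but Lemma \ref{le:block} uses only their bounds. Multiplying \eqref{eq:block} by the density in \eqref{eq:label-intensity} and using \eqref{eq:initial}, we find
\begin{align}
E_\theta[\Psi_h(\pi)]
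&\le h_0^{-1/2}+\int_h^{h_0}E_\theta\Big[\Phi_u(\pi^u)-\frac{2\sqrt{n(u)u}}\kappa\,\Phi_u(\pi^u)^2+\frac{3\kappa}{\sqrt{n(u)u}}\Big]\frac{du}u\nonumber\\
&\le h_0^{-1/2}+\int_h^{h_0}\frac{4\kappa}{\sqrt{n(u)u}}\,\frac{du}u.
\end{align}
The last step uses $r-sr^2\le1/(4s)$ for $s>0$.

\emph{Sum over the levels.} If $l(u)=l<N$, then $u>h_{l+1}$. These values of $u$ contribute at most $8\kappa(n_lh_{l+1})^{-1/2}$ to the integral. The values with $l(u)=N$ contribute at most $8\kappa(Vh)^{-1/2}$. Summing over $l$ gives \eqref{eq:claim-Psi}.
\end{proof}

\subsection{The effective model on finitely many points}

For a permutation $\tau$ and a subset $I$ of its domain, let $\tau_I$ be the induced permutation of $I$. It maps $x\in I$ to the first element of $I$ in the sequence $\tau(x),\tau^2(x),\ldots$

Let $\sigma$ be a permutation of $n$ points. The \emph{effective model} associated with $\sigma$ is the random permutation $\sigma\zeta$, where $\zeta$ is an $n$-cycle chosen with probability proportional to $\theta^{\cyc(\sigma\zeta)}$. In the application, $\sigma$ is all that remains of the original couplings. The next lemma says that it is forgotten as $n\to\infty$.

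\begin{lemma}[Independence of the internal structure]
\label{le:effective}
Fix $\theta>0$ and $m\ge1$. Uniformly in permutations $\sigma$ without fixed points, sets $I$ of $m$ points, and permutations $\rho$ of $I$, the effective model satisfies
\begin{align}
\label{eq:ewens}
\operatorname{Prob}\big((\sigma\zeta)_I=\rho\big)=\frac{\theta^{\cyc(\rho)}}{\theta(\theta+1)\cdots(\theta+m-1)}+o(1)\qquad\text{as }n\to\infty.
\end{align}
In particular, the law of the partition of $I$ by the cycles of $\sigma\zeta$ tends to $\Ew$.
\end{lemma}

\begin{proof}
For $z\in\C$ and a permutation $\tau$ of the $n$ points, let $Z_\tau(z)$ be the uniform average of $z^{\cyc(\tau\zeta)}$ over all $n$-cycles $\zeta$. Put $b_n(z):=\binom{z+n-1}n$. This polynomial has no zeros in the half-plane $\re z>0$.

\emph{Step 1.} We claim that
\begin{align}
\label{eq:Z-limit}
Z_\tau(z)/b_n(z)\to1,
\end{align}
uniformly for $z$ in compact subsets of that half-plane and $\tau$ with at most $m$ fixed points. By Fact \ref{fact:characters},
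\begin{align}
\label{eq:Z-series}
\frac{Z_\tau(z)}{b_n(z)}=\sum_{j=0}^{n-1}q_jr_j,\qquad r_j:=\prod_{i=1}^j\frac{z-i}{z+n-i},
\end{align}
where $\sum_jq_jt^j=(1-t)^{-1}\prod_\gamma(1-t^{|\gamma|})$ and $\gamma$ runs over the cycles of $\tau$. We have $|z+n-i|\ge n-i$ and $|1-z/i|^2\le\exp(-2\re z/i+|z|^2/i^2)$. Hence, with $C$ depending only on the compact set,
\begin{align}
|r_j|\le Cj^{-\re z}\binom{n-1}j^{-1}\qquad(1\le j\le n-1).
\end{align}
The generating function shows that $q_0=1$, that $|q_j|=|q_{n-1-j}|$, and that $|q_j|$ is at most the number of sets of cycles of total length at most $j$. Such a set contains at most $j/2$ nontrivial cycles, and $\tau$ has at most $n/2$ of them. Thus, for $1\le j\le(n-1)/2$,
\begin{align}
|q_j|\le2^mj\binom{\lfloor n/2\rfloor}{\lfloor j/2\rfloor}\le2^mj\binom nj^{1/2}\le2^{m+1}j\binom{n-1}j^{1/2}.
\end{align}
In \eqref{eq:Z-series}, the term $j=0$ equals $1$ and the term $j=n-1$ is $O(n^{-\re z})$. The remaining terms are bounded in total by a constant times
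\begin{align}
\sum_{1\le j\le(n-1)/2}j\binom{n-1}j^{-1/2}.
\end{align}
This tends to $0$ by dominated convergence, because $\binom{n-1}j\ge2^j$ in this range. Claim \eqref{eq:Z-limit} follows.

\emph{Step 2.} For a permutation $\rho$ of $I$, let $y_\rho(z)$ be the uniform average over $\zeta$ of
\begin{align}
b_n(z)^{-1}z^{\cyc(\sigma\zeta)-\cyc(\rho)}\,1_{\{(\sigma\zeta)_I=\rho\}}.
\end{align}
This function is holomorphic for $\re z>0$. Let $\nu$ be a permutation of $I$, extended by the identity. For any $\tau$, the permutations $\nu\tau$ and $\tau$ have the same cycles disjoint from $I$, and $(\nu\tau)_I=\nu\tau_I$. Therefore
\begin{align}
\label{eq:linear-system}
\sum_\rho z^{\cyc(\nu\rho)}y_\rho(z)=\frac{Z_{\nu\sigma}(z)}{b_n(z)},
\end{align}
where the cycles of $\nu\rho$ are counted in $I$. Since $\nu\sigma$ has at most $m$ fixed points, the right-hand side tends to $1$ by Step 1.

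The matrix $(z^{\cyc(\nu\rho)})_{\nu,\rho}$ does not depend on $n$. It is invertible for $z\notin\Z$ by Fact \ref{fact:characters}, and all its row sums equal $z(z+1)\cdots(z+m-1)$. Take a small circle around $\theta$ which lies in the half-plane and avoids $\Z$. On this circle, \eqref{eq:linear-system} gives the uniform convergence
\begin{align}
y_\rho(z)\to\frac1{z(z+1)\cdots(z+m-1)}.
\end{align}
By Cauchy's formula it holds at $z=\theta$ as well. The left-hand side of \eqref{eq:ewens} equals $\theta^{\cyc(\rho)}y_\rho(\theta)b_n(\theta)/Z_\sigma(\theta)$, so the lemma follows.
\end{proof}

\subsection{Reduction to the effective model}

In this subsection we work along a sequence of models satisfying \eqref{eq:assumption-PD}. Limits as $V\to\infty$ refer to this sequence. We keep the symbols $P_\theta$ and $E_\theta$ when the probability space is enlarged.

The reduction rests on one observation. If the tails of $k$ links lie close together on one cycle, then these links act like a single cycle of length $k+1$.

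\begin{lemma}[Reduction to one random cycle]
\label{le:reduction}
Fix $k\ge2$. On an enlarged probability space there are an event $\cH$ and a random permutation $\tilde\pi$ of $\Lambda$, equal to $\pi$ outside $\cH$, with the following properties.
\begin{enumerate}
\item[(a)] $\limsup_{V\to\infty}P_\theta(\cH^c,\ p_1(\pi)\ge1/k)\le\kappa/k$.
\item[(b)] On $\cH$ one has $\tilde\pi=\pi^0\zeta$, with a random permutation $\pi^0$ and a cycle $\zeta=(z\,y_1\,\ldots\,y_k)$. Given $\cH$, $\pi^0$, and $z$, the law of $(y_1,\ldots,y_k)$ on the tuples of distinct sites of $\Lambda\setminus\{z\}$ is proportional to $\theta^{\cyc(\pi^0\zeta)}$.
\item[(c)] $\sup_i|p_i(\tilde\pi)-p_i(\pi)|\to0$ in probability as $V\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
\begin{align}
G:=\min\Big\{V^2\min_{x\ne y}W_{xy},\ \sqrt V\Big\},\qquad a:=\Big\lfloor\frac V{4k^2G}\Big\rfloor,\qquad r:=\lfloor G^{1/3}\rfloor.
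\end{align}
All three numbers tend to infinity, and $ra/V\to0$. We assume that $V$ is large. Under $P$, write $\omega$ as the union of independent Poisson processes $\omega^-$ and $\omega^+$, where $\omega^+$ has intensity $GV^{-2}dt$ for every ordered pair of sites. The links of $\omega^+$ are called \emph{special}. Let $\pi^-:=\pi(\omega^-)$.

\emph{Step 1: Arcs.} An \emph{arc} is a sequence of $a$ distinct sites $z,\pi^-(z),\ldots,(\pi^-)^{a-1}(z)$. Its \emph{trace} is the union of the strands of these sites in $\omega^-$.

Suppose that $p_1(\pi)\ge1/k$ and $|\omega^+|\le kG$. A strand of $\omega^-$ which contains no endpoint of a special link is also a strand of $\omega$. Hence $\pi$ and $\pi^-$ differ on at most $2kG$ sites. The longest cycle of $\pi$ can thus be cut into at most $2kG$ segments along which $\pi$ follows $\pi^-$. These segments contain at least $V/(ka)-2kG\ge r$ disjoint arcs. By \eqref{eq:mecke}, $E_\theta[|\omega^+|]\le\kappa G$. Markov's inequality yields
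\begin{align}
\label{eq:arcs}
P_\theta\big(p_1(\pi)\ge1/k,\text{ there are no $r$ disjoint arcs}\big)\le\kappa/k.
\end{align}

\emph{Step 2: Hubs.} Condition on $\omega^-$ and the twist, and suppose that $r$ disjoint arcs exist. Choose them by a fixed rule. Let $T_1,\ldots,T_r$ be their traces and $T:=\bigcup_iT_i$. At almost every time, $T$ contains $ra$ points. By \eqref{eq:mecke}, the expected number of special links with both endpoints in $T$ is at most $\kappa G(ra/V)^2\le\kappa r^2/G$, which tends to $0$.

Let $\cE_i$ be the set of possible links with one endpoint in $T_i$ and the other one outside $T$. These sets are disjoint. We call the $i$-th arc a \emph{hub} if $\omega^+\cap\cE_i$ consists of exactly $k$ links, all with their tail in $T_i$. The special links in $\cE_i$ with tail in $T_i$ have total intensity
\begin{align}
s:=G\,\frac aV\Big(1-\frac{ra}V\Big)\to\frac1{4k^2},
\end{align}
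and the same holds for those with head in $T_i$. Condition on all links other than $\omega^+\cap\cE_i$. Adding $j$ links multiplies $\theta^{\cyc}$ by a factor in $[\kappa^{-j},\kappa^j]$. Hence the $i$-th arc is a hub with conditional probability at least
\begin{align}
\eta:=e^{-2\kappa s}\,\frac{(s/\kappa)^k}{k!},
\end{align}
which stays bounded away from $0$ as $V\to\infty$. The probability that there is no hub is at most $(1-\eta)^r\to0$.

Let $\cH$ be the event that $r$ disjoint arcs exist, no special link has both endpoints in $T$, and there is a hub. Together with \eqref{eq:arcs}, we have proved (a).

\emph{Step 3: The action of a hub.} On $\cH$, take the hub with the smallest index. Let $z$ be its first site and $O$ the set of its other $a-1$ sites. Number its links $e_1,\ldots,e_k$ in the order in which their tails are met along the trace. Put $\omega^0:=\omega\setminus\{e_1,\ldots,e_k\}$ and $\pi^0:=\pi(\omega^0)$. No other special link touches the trace of the hub, so this trace consists of strands of $\omega^0$. Let $y_i$ be the site whose strand in $\omega^0$ contains the head of $e_i$. It does not belong to the hub.

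Assume that $y_1,\ldots,y_k$ are distinct, and follow the strands of $\omega$.
\begin{itemize}
\item Starting at $z$, we run along the hub, cross $e_1$, and arrive at $\pi^0(y_1)$.
\item Starting at $y_i$ with $i<k$, we cross $e_i$, run along the hub, cross $e_{i+1}$, and arrive at $\pi^0(y_{i+1})$.
\item Starting at $y_k$, we cross $e_k$, run along the rest of the hub, and arrive at $(\pi^0)^a(z)$.
\end{itemize}
The sites passed in between are exactly those of $O$, and all other strands are those of $\omega^0$. Consequently, with $\zeta=(z\,y_1\,\ldots\,y_k)$, the permutations $\pi$ and $\pi^0\zeta$ induce the same permutation of $\Lambda\setminus O$, and neither has a cycle contained in $O$. Thus
\begin{align}
\label{eq:same-cycles}
\cyc(\pi)=\cyc(\pi^0\zeta)\qquad\text{and}\qquad\sup_i|p_i(\pi)-p_i(\pi^0\zeta)|\le a/V.
\end{align}

\emph{Step 4: The law of the heads.} Condition on $\cH$ and on everything except the sites of the heads of $e_1,\ldots,e_k$. Moving these heads to other sites outside $T$ changes neither $\cH$ nor the choice of the hub. Hence $(y_1,\ldots,y_k)$ ranges over a product set with $(V-ra)^k$ elements, with probabilities proportional to $\theta^{\cyc(\pi)}$.

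We compare this law with the one described in (b). By \eqref{eq:same-cycles}, the two are proportional to the same weight on a common set of $(1-o(1))V^k$ tuples. All weights lie between $\kappa^{-k}\theta^{\cyc(\pi^0)}$ and $\kappa^k\theta^{\cyc(\pi^0)}$. The total variation distance of the two laws therefore tends to $0$, uniformly in the conditioning. Using a maximal coupling, we replace $(y_1,\ldots,y_k)$ by a tuple with exactly the law in (b), and we set $\tilde\pi:=\pi^0\zeta$ on $\cH$. Then (b) holds, and (c) follows from \eqref{eq:same-cycles}.
\end{proof}

It remains to combine Lemmas \ref{le:effective} and \ref{le:reduction}.

\begin{proof}[Proof of Theorem \ref{thm:PD}]
Pass to a subsequence along which $p(\pi)$ converges in law to some $p$. Consider the partitions $\Pi$ without singletons. The corresponding functions $f_\Pi$ and the constants span the algebra generated by the power sums $\sum_ip_i^j$, $j\ge2$. These power sums are continuous on $\Delta$ and separate its points. By the Stone--Weierstrass theorem and Ewens' sampling formula, it suffices to find a random variable $M\in[0,1]$ with
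\begin{align}
\label{eq:goal}
E[f_\Pi(p)]=\Ew(\Pi)\,E[M^m]
\end{align}
for all $m\ge2$ and all partitions $\Pi$ of $\{1,\ldots,m\}$ without singletons.

We use the objects from Lemma \ref{le:reduction}. By (c), $p(\tilde\pi)$ converges in law to $p$ for every $k$. We call a quantity \emph{negligible} if its absolute value tends to $0$ under $\lim_{k\to\infty}\limsup_{V\to\infty}$. Constants $c,C>0$ depend only on $\theta$.

On $\cH$, put $Y:=\{z,y_1,\ldots,y_k\}$. Let $A$ be the union of the cycles of $\pi^0$ containing at least two points of $Y$, and $A_1$ the union of those containing exactly one. Outside $\cH$, put $A=A_1=\emptyset$. For $x\in A$, let $\nxt(x)$ be the first point of $Y$ in the sequence $x,\pi^0(x),\ldots$ Since $\tilde\pi=\pi^0$ off $Y$, the sites $x$ and $\nxt(x)$ lie in the same cycle of $\tilde\pi$. Finally, let $x_1,\ldots,x_m$ be uniform sites, independent of each other and of everything else.

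\emph{Step 1: Identification of the effective model.} Condition on $\cH$, $\pi^0$, $z$, and the set $Y$. Suppose that $Y':=Y\cap A$ is not empty, and let $n:=|Y'|$. The permutation $\sigma:=\pi^0_{Y'}$ has no fixed points, and $\zeta':=\zeta_{Y'}$ is an $n$-cycle. We have $\tilde\pi_Y=\pi^0_Y\zeta$, and $Y\setminus Y'$ is the set of fixed points of $\pi^0_Y$. Hence every cycle of $\tilde\pi_Y$ meets $Y'$, and
\begin{align}
\tilde\pi_{Y'}=\sigma\zeta'.
\end{align}
In particular, $\cyc(\tilde\pi)-\cyc(\sigma\zeta')$ is fixed by the conditioning. By (b), $\zeta$ ranges over all $(k+1)$-cycles on $Y$, and every $n$-cycle on $Y'$ is induced by the same number of them. Thus $\tilde\pi_{Y'}$ is distributed exactly as the effective model associated with $\sigma$.

\emph{Step 2: Hitting estimates.} Condition on $\cH$, $\pi^0$, and $z$ only. Deleting $y_i$ from the cycle $\zeta$ changes $\zeta$ by a transposition. Hence, given the other $y_j$, each of the $V-k$ possible values of $y_i$ has probability between $\kappa^{-2}/V$ and $2\kappa^2/V$, provided $V\ge2k$. Let $U\subseteq\Lambda$ be fixed and $u:=|U|/V$. Comparison with binomial variables gives, for $V$ large depending on $k$,
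\begin{align}
\label{eq:hit}
P_\theta(|U\cap Y|\le1\mid\cH,\pi^0,z)&\le3e^{-cku},\\
\label{eq:miss}
P_\theta(y_1,\ldots,y_k\notin U\mid\cH,\pi^0,z)&\ge(1-2\kappa^2u)_+^k.
\end{align}

\emph{Step 3: The set $A$ is finely divided by $Y$.} Let $\mathcal D$ be the event that $x_1,x_2\in A$ and $\nxt(x_1)=\nxt(x_2)$. On $\mathcal D$, up to exchanging the indices, we have $x_2=(\pi^0)^j(x_1)$ for some $j\ge0$ such that the $j$ distinct sites $x_1,\ldots,(\pi^0)^{j-1}(x_1)$ avoid $Y$. By \eqref{eq:hit},
\begin{align}
\label{eq:collision}
P_\theta(\mathcal D)\le\frac6V\sum_{j\ge0}e^{-ckj/V}\le\frac Ck.
\end{align}
The map $\nxt$ takes $n$ values. By the Cauchy--Schwarz inequality, the probability of $\mathcal D$ given $\pi^0$ and $Y$ is at least $(|A|/V)^2/n$. Hence
\begin{align}
\label{eq:n-large}
P_\theta(x_1,x_2\in A,\ n\le\sqrt k)\le C/\sqrt k.
\end{align}

\emph{Step 4: $E_\theta[|A_1|]/V$ is negligible.} Fix $K\ge1$. We sort the cycles of $\pi^0$ by their relative length $u$.
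\begin{itemize}
\item The cycles with $u<1/(Kk)$ contribute at most $2/K$, because $|Y|=k+1$.
\item The cycles with $u>K/k$ contribute at most $3e^{-cK}$, by \eqref{eq:hit}.
\item Consider the cycles with $1/(Kk)\le u\le K/k$. The one containing $z$ contributes at most $K/k$. By \eqref{eq:miss}, each of the others is also a cycle of $\tilde\pi$ with conditional probability at least $e^{-4\kappa^2K}$, if $k$ is large. Hence their expected total relative length is at most
\begin{align}
\label{eq:intermediate}
e^{4\kappa^2K}E_\theta\Big[\sum_ip_i(\tilde\pi)1_{\{1/(Kk)\le p_i(\tilde\pi)\le K/k\}}\Big].
\end{align}
\end{itemize}
The sum in \eqref{eq:intermediate} is a bounded upper semicontinuous function on $\Delta$. The upper limit of its expectation as $V\to\infty$ is therefore at most $E[\sum_ip_i1_{\{p_i\le K/k\}}]$, which tends to $0$ as $k\to\infty$. Letting $K\to\infty$ last completes this step.

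\emph{Step 5: Conclusion.} We claim that it has negligible probability that $x_1\notin A$ while $x_1$ and $x_2$ lie in the same cycle of $\tilde\pi$. The part of this event outside $\cH$ has probability at most $(1+\kappa)/k+o(1)$ by (a). The part with $x_1\in A_1$ is covered by Step 4. In the remaining case, the cycle of $x_1$ under $\pi^0$ avoids $Y$ and contains $x_2$. By \eqref{eq:hit}, this has probability at most $\sup_{u>0}3ue^{-cku}\le C/k$. The claim follows.

Since $\Pi$ has no singletons, the claim allows us to restrict the event that $\tilde\pi$ induces $\Pi$ on $x_1,\ldots,x_m$ to the event $\{x_1,\ldots,x_m\in A\}$, with a negligible error. By \eqref{eq:collision} and \eqref{eq:n-large}, we may also assume that $n>\sqrt k$ and that the points $\nxt(x_i)$ are distinct. Step 1 and Lemma \ref{le:effective} now show that
\begin{align}
E_\theta[f_\Pi(p(\tilde\pi))]-\Ew(\Pi)\,E_\theta[(|A|/V)^m]
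\end{align}
is negligible. For each $k$, let $M_k$ be a limit point in law of $|A|/V$ as $V\to\infty$, and let $M$ be a limit point in law of $M_k$ as $k\to\infty$. These choices do not depend on $\Pi$, and \eqref{eq:goal} follows.
\end{proof}

\section{Long-range order}
\label{sec:order}

We apply the general results to dyadic cubes. To cover all spins at once, we place $2S$ sites at every point of $Q$.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:cycles}]
Let $\Lambda:=Q\times\{1,\ldots,2S\}$, so that $V=2S|Q|$, and let $N:=\lceil\log_2L\rceil$. For $0\le l\le N$, the blocks of $\cP_l$ are the non-empty sets
\begin{align}
\big(Q\cap(2^lv+\{0,\ldots,2^l-1\}^d)\big)\times\{1,\ldots,2S\},\qquad v\in\Z^d.
\end{align}
There are $\lceil L2^{-l}\rceil^d$ of them. Since $2^l<2L$, we get
\begin{align}
\label{eq:block-sizes}
2S\cdot3^{-d}2^{dl}\le n_l\le2S\cdot2^{dl}.
\end{align}
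We take $w_l:=c_1\beta(l+1)^44^{-dl}$ with a constant $c_1>0$. Sites over points $x\ne y$ can share a block of $\cP_l$ only if $2^l>|x-y|$, and
\begin{align}
\sum_{l:\,2^l>|x-y|}(l+1)^44^{-dl}\le C_d\,\frac{\log^4(1+|x-y|)}{|x-y|^{2d}}.
\end{align}
We use the weights and the twist from Fact \ref{fact:toth} with $w_*:=\sum_{l\ge0}w_l$. By \eqref{eq:assumption}, they satisfy \eqref{eq:domination} for $c_1:=c_0/(4C_d)$. By \eqref{eq:block-sizes}, the ratios $n_l/n_{l-1}$ are bounded and $g_l\ge c_2\beta(l+1)^4$ with some $c_2=c_2(d,S,c_0)>0$. Consequently,
\begin{align}
\label{eq:R-bound}
R\le C\beta^{-1/3}\qquad\text{and}\qquad V^2\min_{x\ne y}W_{xy}\ge g_N\to\infty\quad\text{as }L\to\infty.
\end{align}

\emph{Cycles.} By Theorem \ref{thm:PD}, every limit point of the law of $p(\pi)$ is the law of some $MX$. Theorem \ref{thm:blocks} gives
\begin{align}
\label{eq:long-mass}
E_\theta\Big[\sum_ip_i(\pi)1_{\{p_i(\pi)\ge\delta\}}\Big]\ge1-22\kappa(\sqrt\delta+R).
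\end{align}
The sum is upper semicontinuous on $\Delta$, and its value at $MX$ is at most $M$. Letting $L\to\infty$ and then $\delta\downarrow0$, we obtain $E[M]\ge1-C\kappa\beta^{-1/3}$. For $S=1/2$ this is Theorem \ref{thm:cycles}.

\emph{Long-range order.} Now let $\theta=2$. We differentiate \eqref{eq:toth} twice at $s=0$ and use the rotation invariance of $H$:
\begin{align}
\frac1{|Q|^2}\sum_{x,y\in Q}\sk{\bS_x\cdot\bS_y}_{\beta,0}
=\frac3{|Q|^2}\sk{(S_Q^3)^2}_{\beta,0}=3S^2E_2\Big[\sum_ip_i(\pi)^2\Big].
\end{align}
For $X$ with law $\PD(2)$ one has $E[\sum_iX_i^2]=1/3$. Thus every limit point of the right-hand side has the form $S^2E[M^2]$. Since $E[M^2]\ge2E[M]-1$, claim \eqref{eq:lro} follows.

\emph{Magnetization.} Let $F(s):=\log\sk{e^{sS_Q^3}}_{\beta,0}$. This function is convex and $F(0)=0$. Because $S_Q^3$ commutes with $H$, we have
\begin{align}
\sk{S_Q^3}_{\beta,b}=F'(\beta b)\ge\frac{F(\beta b)}{\beta b}.
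\end{align}
We apply Jensen's inequality to \eqref{eq:toth}. Note that $\log\cosh r\ge\max\{0,r-\log2\}$ and that at most $1/\delta$ cycles have length at least $\delta V$. With \eqref{eq:long-mass}, we get for $s>0$
\begin{align}
F(s)\ge E_2\Big[\sum_\gamma\log\cosh\frac{s|\gamma|}2\Big]\ge\frac{sV}2\big(1-44(\sqrt\delta+R)\big)-\frac{\log2}\delta.
\end{align}
We take $s=\beta b$, divide by $s|Q|$, and let $L\to\infty$ and then $\delta\downarrow0$. In view of \eqref{eq:R-bound}, this proves \eqref{eq:magnetization}.
\end{proof}

\begin{remark}
Let $\theta=1$, and let $J$ be translation invariant, summable, and subject to \eqref{eq:assumption}. Then $\pi$ is defined on all of $\Z^d$. A finite cycle is also a cycle of the model in any box which contains its strands. Averaging over the points of $Q_L$ and using Theorem \ref{thm:blocks}, we see that the origin lies in an infinite cycle with probability at least $1-C\beta^{-1/3}$.
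\end{remark}

\begin{remark}
The method needs the effective couplings to diverge. It gives no information on couplings of finite range, nor on $\alpha\ge2d$ in dimensions $d\ge3$. We do not expect the exponent $1/3$ in \eqref{eq:def-R} to be optimal. Finally, we do not prove that the total mass $M$ of the macroscopic cycles is deterministic.
\end{remark}

\appendix
\section{Appendix: Cycle representation and characters}

\paragraph{Cycle representation.}
The following formula is due to T\'oth \cite{Tot93} for $S=1/2$. The extension to higher spins goes back to Nachtergaele \cite{Nac94}.

\begin{fact}[Spins and cycles]
\label{fact:toth}
Let $\Lambda=Q\times\{1,\ldots,2S\}$. Put $W_{(x,i),(y,j)}:=\beta J_{xy}/4$ for $x\ne y$ and $W_{(x,i),(x,j)}:=w_*$ with any $w_*\ge0$. Let the twist be uniformly distributed on the permutations which preserve every set $\{x\}\times\{1,\ldots,2S\}$. Then, for all real $s$,
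\begin{align}
\label{eq:toth}
\sk{e^{sS_Q^3}}_{\beta,0}=E_2\Big[\prod_{\gamma\text{ cycle of }\pi}\cosh\frac{s|\gamma|}2\Big].
\end{align}
\end{fact}

To see this, let $U_\tau$ permute the factors of $(\C^2)^{\otimes\Lambda}$ according to $\tau$. The operator $E[U_{\pi_*}]$ projects onto the vectors which are symmetric at every $x\in Q$. On its range, $\bS_x$ is the sum of the $2S$ spins $1/2$ placed at $x$. The scalar product of two such spins at different sites $v,v'\in\Lambda$ equals $\frac12U_{(v\,v')}-\frac14$. Consider
\begin{align}
\mathcal L:=\sum_{v,v'\in\Lambda}W_{vv'}(U_{(v\,v')}-1).
\end{align}
This operator commutes with the projection, and on its range it equals $-\beta H$ up to an additive constant. Moreover, $e^{\mathcal L}=E[U_{\pi_1}]$. Hence $\Tr e^{sS_Q^3}e^{-\beta H}$ is a constant multiple of
\begin{align}
E\big[\Tr e^{sS_Q^3}U_\pi\big]=E\Big[\prod_\gamma2\cosh\frac{s|\gamma|}2\Big].
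\end{align}
Dividing by the value at $s=0$ gives \eqref{eq:toth}.

\paragraph{Characters.}
The first formula below is a form of a result of Stanley \cite{Sta11}.

\begin{fact}[Consequences of the character expansion]
\label{fact:characters}
\mbox{}
\begin{enumerate}
\item Let $\tau$ be a permutation of $n$ points with cycles $\gamma$, and define $q_j$ by $\sum_jq_jt^j=(1-t)^{-1}\prod_\gamma(1-t^{|\gamma|})$. The average of $z^{\cyc(\tau\zeta)}$ over all $n$-cycles $\zeta$ equals
\begin{align}
\sum_{j=0}^{n-1}q_j\binom{z+n-1-j}n.
\end{align}
\item For $z\in\C\setminus\Z$, the matrix $(z^{\cyc(\nu\rho)})_{\nu,\rho}$, indexed by the permutations of a finite set, is invertible.
\end{enumerate}
\end{fact}

We recall the derivation; see \cite[Chapter 7]{Sta99} for the background. Let $\chi^\lambda$ be the irreducible character of the symmetric group on $n$ points with Young diagram $\lambda$, and let $d_\lambda$ be its dimension. The Frobenius formula and the hook-content formula give
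\begin{align}
z^{\cyc(\tau)}=\frac1{n!}\sum_\lambda d_\lambda\,C_\lambda(z)\,\chi^\lambda(\tau),\qquad C_\lambda(z):=\prod_{(i,j)\in\lambda}(z+j-i).
\end{align}
Thus convolution with $z^{\cyc}$ has the eigenvalues $C_\lambda(z)$, which proves the second statement.

The average of $\chi^\lambda(\tau\zeta)$ over the $n$-cycles equals $\chi^\lambda(\tau)\chi^\lambda(\zeta)/d_\lambda$. By the Murnaghan--Nakayama rule, $\chi^\lambda(\zeta)=(-1)^j$ for the hook $\lambda=(n-j,1^j)$, and $\chi^\lambda(\zeta)=0$ if $\lambda$ is not a hook. For the hook, $C_\lambda(z)/n!=\binom{z+n-1-j}n$. The hook representation is the $j$-th exterior power of the standard representation of dimension $n-1$. In the standard representation, $\det(1-t\tau)=(1-t)^{-1}\prod_\gamma(1-t^{|\gamma|})$. Hence $(-1)^j\chi^\lambda(\tau)=q_j$, and the first statement follows.

\end{document}
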